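\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\caA}{\mathcal A}
\newcommand{\caK}{\mathcal K}
\newcommand{\an}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sk}{sk}

\begin{document}

\title{Collapse of interacting lattice animals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study lattice trees and lattice animals in dimension $d\ge2$ with an
attraction between neighbouring monomers. On the nearest neighbour lattice we
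prove that there is an extended phase, which survives a weak attraction, and a
collapsed phase, in which the partition function has a correction of surface
order and the size exponent is $1/d$. For site animals on spread-out lattices we
prove that the free energy is singular: there is a collapse transition, and it
is of first order.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bbG$ be a graph with vertex set $\bbZ^d$, $d\ge2$. It will be either the
nearest neighbour lattice or the spread-out lattice of range $L$, in which $x$
and $y$ are neighbours when $0<\|x-y\|_\infty\le L$. A \emph{lattice animal} is
a finite connected subgraph of $\bbG$. Animals without cycles are
\emph{lattice trees}, and animals that are induced subgraphs are \emph{site
animals}. With a reward for each pair of neighbouring vertices, these are the
standard models of a branched polymer in a poor solvent.

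Such a polymer has long been expected to collapse to a compact globule when the
reward is large, and its free energy is expected to be singular at the
transition \cite{DH,M+}. There is much numerical and field-theoretic support for
this, see \cite{HG,JS}. The rigorous results known to us concern the existence,
convexity and bounds of the free energy \cite{M+,FGSW}, directed animals
\cite{Dhar}, and one special curve of parameters on which the model reduces to
percolation. Here we construct both phases on the nearest neighbour lattice, for
trees, for site animals and for all models in between. For spread-out site
animals we prove that the conjectured singularity exists. The proofs develop an
idea used by Betz, Sch\"afer and Taggi \cite{BST} for interacting polygons: empty
space is unlikely when there are enough ways of filling it.

\section{The model of interacting lattice animals}

\subsection{Definitions and results}
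Let $D$ be the degree of $\bbG$. For $A\subset\bbZ^d$, let $\partial A$ be the
set of edges with exactly one endpoint in $A$. We write an animal as
$\an=(A,B)$, with vertex set $A$ and set of \emph{bonds} $B$. An edge of $\bbG$
which has both endpoints in $A$ and is not a bond is a \emph{contact}. Let
$\con(\an)$ be the number of contacts and $\cyc(\an)=|B|-|A|+1$ the number of
independent cycles. Let $\caA_n$ be the set of animals with $n$ vertices, up to
translation. For $p\in[0,1]$ and $\beta\in\mathbb R$, and with $0^0=1$, define
\[
Z_n(\beta)=\sum_{\an\in\caA_n}
\big(pe^{\beta}\big)^{\cyc(\an)}\big((1-p)e^{\beta}\big)^{\con(\an)},
\]
and let $\bbP_{n,\beta}$ be the associated probability measure. This is the
two-parameter model of \cite{FGSW,HG}. The case $p=0$ gives interacting trees,
and $p=1$ gives interacting site animals.

Let $v$ be the lexicographically largest step of $\bbG$. Place the first vertex
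of one animal at displacement $v$ from the last vertex of another. Exactly one
edge then joins them, and making it a bond shows that $Z_{n+k}\ge Z_nZ_k$. Since
$|\caA_n|$ grows at most exponentially, the \emph{free energy}
\[
f(\beta)=\lim_{n\to\infty}\tfrac1n\log Z_n(\beta)=\sup_n\tfrac1n\log Z_n(\beta)
\]
is finite. It is convex and non-decreasing. The numbers
$Q_n=Z_n(\beta)e^{-nf(\beta)}$ satisfy
\begin{equation}\label{super}
0<Q_n\le1,\qquad Q_{n+k}\ge Q_nQ_k,\qquad Q_n^{1/n}\to1 .
\end{equation}
Put $\gamma=(d-1)/d$. The mark of a collapsed phase is a surface tension, that
is, decay of $Q_n$ like $\exp(-cn^\gamma)$ \cite{OPB}. Our first result says that
a weak attraction does not produce one.

\begin{theorem}\label{extended}
Let $\bbG$ be the nearest neighbour lattice and $p\in[0,1]$. There is
$\beta_1>0$ such that for every $\beta\le\beta_1$ there is $C<\infty$ with
\[
Q_n\ge e^{-C(\log n)^2}\qquad\text{for all }n\ge2 .
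\]
\end{theorem}

A strong attraction does produce one, and it makes the polymer compact. Let
$U(\an)$ be the union of $A$ with the finite components of $A^c$. Diameters are
taken in the supremum norm.

\begin{theorem}\label{collapsed}
Let $\bbG$ be the nearest neighbour lattice and $p\in[0,1]$. There is
$\beta_2<\infty$ such that for every $\beta\ge\beta_2$ there are
$c,C\in(0,\infty)$ with
\begin{equation}\label{surface}
e^{-Cn^{\gamma}}\le Q_n\le e^{-cn^{\gamma}}\qquad\text{for all }n\ge1 .
\end{equation}
Moreover, for all large $n$,
\begin{align}
\bbP_{n,\beta}\big(|\partial U(\an)|>Cn^\gamma\big)&\le e^{-cn^\gamma},
\label{outer}\\
\bbP_{n,\beta}\big(\diam A>Cn^{1/d}\log n\big)&\le e^{-cn^{1/(2d)}}.
\label{diameter}
\end{align}
\end{theorem}

Since $\diam A\ge n^{1/d}-1$ always, the size exponent in this phase is $1/d$.
For $d=2$, the bound \eqref{outer} gives a diameter of order $\sqrt n$ without
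the logarithm.

Our last result concerns the transition itself.

\begin{theorem}\label{firstorder}
Let $\bbG$ be the spread-out lattice and $p=1$. There are $c,C,L_0\in(0,\infty)$,
depending only on $d$, such that for every $L\ge L_0$ there is a point
$\beta_c\in[cD^{-1}\log D,\,CD^{-1}\log D]$ at which
\[
f'(\beta_c-)\le C\sqrt D,\qquad f'(\beta_c+)\ge \tfrac12D-C\sqrt D .
\]
In particular $f$ is not differentiable at $\beta_c$.
\end{theorem}

Thus the mean number of occupied neighbours of a monomer jumps at $\beta_c$ from
$O(\sqrt D)$ to $D-O(\sqrt D)$.

\subsection{Discussion of the model}
As in \cite{BST}, it helps to express the interaction through the empty sites.
Counting edges gives
$\cyc(\an)+\con(\an)=(\frac D2-1)|A|+1-\frac12|\partial A|$. Set
\[
b=\beta/2,\qquad r(\an)=p^{\cyc(\an)}(1-p)^{\con(\an)},\qquad
\varphi(b)=f(2b)-(D-2)b .
\]
Then, for every $z>0$,
\begin{equation}\label{rewrite}
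Y_n(z):=\sum_{\an\in\caA_n}z^ne^{-b|\partial A|}r(\an)
=\big(ze^{\varphi(b)}\big)^n e^{-\beta}Q_n .
\end{equation}
So the polymer is a lattice gas at fugacity $z=e^{-\varphi(b)}$ which is
constrained to be connected.

The special curve mentioned in the introduction is $e^{\beta}=(1-p)^{-2}$. There
$\bbP_{n,\beta}$ is the law of a percolation cluster with parameter $p$
conditioned to have $n$ vertices. For $p>p_c$, the estimate \eqref{surface} is
then the classical one for finite clusters \cite[Chapter 8]{Gr}, and the free
energy along the curve is singular at $p_c$. This uses the fact that the critical
fugacity is known exactly. No such identity is available for trees or site
animals. For trees at $\beta=0$, Theorem \ref{extended} is due to Janse van
Rensburg \cite{JvR}. For linear polymers, collapse has been proved for partially
directed and for prudent walks \cite{CNP,PT}.

Lemma 3.1 of \cite{BST} bounds the probability that a set is empty by the inverse
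of the partition function of that set, and bounds the latter from below by
filling the set with short polygons. We use this principle in two ways. In
Theorem \ref{extended}, filling sites with leaves pays for a weak attraction; a
related compensation for walks appears in \cite{HH}. In Theorems \ref{collapsed}
and \ref{firstorder} we fill with the dense phase, whose free energy we do not
know. We therefore look at the \emph{smallest} parameter at which every region
can be filled at a small surface cost. There holes are rare, and this improves
the filling bound. Minimality then forces the pressure to vanish. The contours in
the proof of Theorem \ref{firstorder}, and the induction over their size, follow
Pirogov--Sinai theory \cite{Za,FV} and its version for long-range interactions
\cite{LMP}. We use no cluster expansion, since the dilute phase is itself
critical.

For the nearest neighbour lattice we do not prove that a single point separates
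the two phases, or that $f$ is singular. Simulations in two dimensions indicate a
continuous transition in that case \cite{HG}.

\section{Proofs of the Theorems}

Some standard facts on boundaries and on entropy are collected in the appendix.
We will often use the following remark. If a set of bonds already connects a
graph, then any further edge is either a bond, which adds one cycle, or a
contact. Summing over these two states multiplies $r$ by $p+(1-p)=1$.

\subsection{Proof of Theorem \ref{extended}}
Let
$\omega(\an)=e^{-f(\beta)|A|}(pe^\beta)^{\cyc(\an)}((1-p)e^\beta)^{\con(\an)}$,
so that $Q_n=\sum_{\caA_n}\omega$. Choose $\beta_1\in(0,1]$ with
$D\beta_1\le\log(1+e^{-f(1)})$, and let $\beta\le\beta_1$. Fix $s\ge1$ and put
$s'=(D+1)^2s$.

Take an animal with $N\ge s$ vertices and a rooted spanning tree of its bonds.
Repeatedly remove a minimal subtree of descendants with at least $s$ vertices,
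and add what is finally left to the last piece. This partitions $A$ into sets
$A_1,\dots,A_J$ with sizes in $[s,(D+1)s]$. They carry animals
$\an_1,\dots,\an_J$, which are linked by $J-1$ bonds of the spanning tree. We
number them in depth-first order.

Let $X_i$ be the set of vertices in $A_{i+1}\cup\dots\cup A_J$ that have a
neighbour in $A_i$. At most $D\sum_i|X_i|$ further edges join different pieces.
Summing over their states, we see that the animals with given pieces and links
have total weight at most
\begin{equation}\label{pieces}
\prod_{i=1}^J\omega(\an_i)\,e^{(\beta\vee0)D|X_i|}.
\end{equation}

Suppose that $\beta>0$. For $S\subset X_i$, enlarge $\an_i$ by attaching each
vertex of $S$ to its first neighbour in $A_i$ with a bond, and let the other new
edges take either state. The resulting animals $\an_i'$ have total weight at
least $e^{-f(\beta)|S|}\omega(\an_i)$. Summing over $S$ gives at least
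$(1+e^{-f(\beta)})^{|X_i|}\omega(\an_i)$, which dominates the $i$-th factor of
\eqref{pieces}. If $\beta\le0$, we simply take $\an_i'=\an_i$.

The enlarged animals, in their positions, determine the original ones, because a
vertex belongs to $A_i$ for the largest $i$ such that $\an_i'$ contains it. Their
sizes lie in $[s,s']$. Their relative positions and the links are determined by a
plane tree, with at most $4^J$ choices, and by at most $Ds'^2$ choices for each
link. Hence
\[
Q_N\le\sum_{J\ge N/((D+1)s)}\Big(4Ds'^2\sum_{k=s}^{s'}Q_k\Big)^J .
\]
Since $Q_N^{1/N}\to1$, the expression in brackets is at least $1$. So for every
$s$ there is $k\in[s,s']$ with $Q_k\ge(4Ds'^3)^{-1}$. Lemma \ref{allsizes}
completes the proof. \qed

\subsection{Proof of Theorem \ref{collapsed}}
Until further notice, constants depend only on $d$ and $p$, and $b$ is large.

Let $W\subset\bbZ^d$ be finite. A \emph{wired configuration} $\sigma$ in $W$
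consists of an occupied set $A\subset W$ and a set of bonds. All of $W^c$ is
regarded as occupied. The bonds are chosen among the edges that meet $W$ and have
both ends occupied, and the other such edges are contacts. We require that bonds
join every vertex of $A$ to $W^c$. Let $\cyc(\sigma)$ be the number of bonds
minus $|A|$, and set
\[
w(\sigma)=z^{|A|}e^{-b|\partial(W\setminus A)|}
p^{\cyc(\sigma)}(1-p)^{\con(\sigma)},\qquad \Xi_z(W)=\sum_\sigma w(\sigma).
\]
Taking $A=W$ shows that $\Xi_z(W)\ge z^{|W|}$. Call $z\in(0,1]$ \emph{filling} if
\[
\Xi_z(W)\ge e^{-b|\partial W|/2}\qquad\text{for all finite }W .
\]
Thus $z=1$ is filling. Below, $\Lambda$ denotes a cube, and limits in $\Lambda$
are taken as its side tends to infinity.

\begin{lemma}\label{fillNN}
There is a smallest filling $z$, and it satisfies $z\ge c$. For this $z$ the
following hold.
\begin{enumerate}
\item[(a)] In every cube, each site is vacant with probability at most
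$\min(1/4,1/b)$.
\item[(b)] $\psi:=\limsup_\Lambda|\Lambda|^{-1}\log\Xi_z(\Lambda)=0$.
\item[(c)] $\Xi_z(W)\ge e^{-C|\partial W|}$ for all finite $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be filling. Suppose that $H$ is a component of the vacant set of a wired
configuration $\sigma$ in $\Lambda$. Then $H^c$ is connected and all outer
neighbours of $H$ are occupied. Inserting a wired configuration $\sigma'$ in $H$
gives a wired configuration in $\Lambda$ of weight
$w(\sigma)e^{b|\partial H|}w(\sigma')$. This map is injective, so
\[
\bbP(H\text{ is a vacant component})\le
\frac{e^{-b|\partial H|}}{\Xi_z(H)}\le e^{-b|\partial H|/2}.
\]
By Lemma \ref{boundaries}, a site is vacant with probability at most
$\sum_{j\ge1}(Ce^{-b/2})^j$. This proves (a) for every filling $z$. In particular
$|A|\ge|\Lambda|/2$ with probability at least $1/2$. Hence
$e^{-b|\partial\Lambda|/2}\le\Xi_z(\Lambda)\le2C^{|\Lambda|}z^{|\Lambda|/2}$, which
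gives $z\ge c$. The filling condition is closed, so there is a smallest filling
$z$. We fix it, and note that $\psi\ge0$.

We claim that, for all finite $W$,
\begin{equation}\label{improved}
\log\Xi_z(W)\ge\psi|W|-C|\partial W| .
\end{equation}
Let $\sigma$ be a random wired configuration in $\Lambda$, with law
$w/\Xi_z(\Lambda)$. Let $\sigma_x$ record whether $x$ is occupied and which of the
edges $\{x,x+e_i\}$ are bonds. Among these $d$ edges let $g_x,g'_x,g''_x$ be the
numbers of bonds, of contacts, and of edges with exactly one occupied end. Put
\[
t_x=\mathbf 1_{x\in A}\log z+(g_x-\mathbf 1_{x\in A})\log p+g'_x\log(1-p)-bg''_x,
\]
where a term containing $\log0$ is omitted. Then
\[
\log\Xi_z(\Lambda)=\Ent\big((\sigma_x)_{x\in\Lambda}\big)
+\bbE\sum_{x\in\Lambda}t_x+o(|\Lambda|).
\]

For a translate $W'\subset\Lambda$ of $W$, define a wired configuration $\sigma'$
in $W'$ as follows. Keep the occupied sites and the bonds inside $W'$. Each
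component of these bonds has an edge leaving $W'$. If $p<1$, make one such edge
per component a bond and the others contacts. If $p=1$, make all of them bonds.
Then $w(\sigma')>0$, and
\[
\log w(\sigma')\ge\sum_{x\in W'}t_x-C|\partial W|
-b\,\#\{\text{edges leaving $W'$ from a vacant site}\}.
\]
By (a), the last term has expectation at least $-|\partial W|$. Also
$\Ent(\sigma')\ge\Ent((\sigma_x)_{x\in W'})-|\partial W|\log2$. The variational
inequality $\log\Xi_z(W)\ge\Ent(\sigma')+\bbE\log w(\sigma')$ and Lemma
\ref{shearer} now give \eqref{improved}.

With $z'=ze^{-\psi}$, we get
$\Xi_{z'}(W)\ge e^{-\psi|W|}\Xi_z(W)\ge e^{-C|\partial W|}$. As $b$ is large, $z'$
is filling. By minimality $\psi=0$, and (b) and (c) follow.
\end{proof}

We keep this value of $z$. Since the pressure vanishes, the lower bound for the
outside of a set yields an upper bound for its inside.

\begin{lemma}\label{upperNN}
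If $U$ is finite and $U$, $U^c$ are connected, then
$\Xi_z(U)\le e^{C|\partial U|}$.
\end{lemma}

\begin{proof}
Let $U^*$ be the set of sites at supremum distance $1$ from $U$. It is connected,
by Lemma \ref{boundaries}. Let $q=\diam U+4\le C|\partial U|$. In a large cube
$\Lambda$, place all the translates of $U\cup U^*$ by $q\bbZ^d$ that fit. Their
number is $N\sim|\Lambda|q^{-d}$. Join each copy of $U^*$ to the next one in
direction $e_1$, or to $\Lambda^c$ if there is none, by a path of at most $Cq$
sites avoiding the copies of $U$. Let $F$ be the union of these paths and of the
copies of $U^*$, so that $|F|\le CN|\partial U|$. Let $W$ be what remains of
$\Lambda$ after removing $F$ and the copies of $U$.

Occupy $F$, and choose wired configurations independently in $W$ and in each copy
of $U$. Every component of $F$ is adjacent to $\Lambda^c$. Summing over the states
of the remaining edges therefore gives a factor at least $1$, and
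\[
\Xi_z(\Lambda)\ge z^{|F|}\,\Xi_z(W)\,\Xi_z(U)^N
\ge e^{-C(|F|+|\partial\Lambda|)}\,\Xi_z(U)^N .
\]
Here we used Lemma \ref{fillNN}(c) and $z\ge c$. Now take logarithms, divide by
$N$, and apply Lemma \ref{fillNN}(b).
\end{proof}

\begin{proof}[Proof of \eqref{surface} and \eqref{outer}]
Let $\an$ be an animal and $U=U(\an)$. Then $U$ and $U^c$ are connected, and
$|\partial A|=|\partial U|+|\partial(U\setminus A)|$. Make one edge of
$\partial U$ a bond and the others contacts, or all of them bonds if $p=1$. This
turns $\an$ into a wired configuration in $U$. By Lemma \ref{upperNN}, the animals
with a given $U$ contribute at most $e^{-(b-C)|\partial U|}$ to $Y_n(z)$. By Lemma
\ref{boundaries}, for $b$ large and any $j$,
\begin{equation}\label{tail}
\text{the animals with $|\partial U|\ge j$ contribute at most $e^{-j}$ to $Y_n(z)$.}
\end{equation}
Since $|\partial U|\ge2dn^\gamma$, we obtain $Y_n(z)\le e^{-2dn^\gamma}$.

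From now on constants may depend on $b$. Take a cube $\Lambda$ of side $t$ and a
wired configuration with $|A|\ge t^d/2$. Such configurations have total weight at
least $\frac12e^{-C|\partial\Lambda|}$. Occupy the shell $\Lambda^*$ and sum over
the states of its edges. This produces distinct animals, and shows that
$Y_k(z)\ge e^{-Ct^{d-1}}$ for some $k\in[t^d/2,(t+2)^d]$.

In view of \eqref{rewrite}, these two bounds force $z=e^{-\varphi(b)}$, so that
$Y_n(z)=e^{-\beta}Q_n$. Lemma \ref{allsizes} gives the lower bound in
\eqref{surface}. The upper bound holds for large $n$. It extends to all $n$,
because $Q_n=1$ for one $n$ would give $Q_{jn}=1$ for all $j$. Finally,
\eqref{outer} follows from \eqref{tail} and the lower bound.
\end{proof}

\begin{proof}[Proof of \eqref{diameter}]
We will cut a long animal into many small pieces and trade them for a single
globule. Write $c_0,C_0$ for the constants in \eqref{surface}. Let
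$\eps=\eps_0/\log n$, where first $\eps_0$ is chosen small and then $K$ large. By
symmetry, it suffices to treat animals that meet more than $Kn^{1/d}\log n$ of the
hyperplanes $\{x_1=t\}$.

Let $a(t)$ be the number of vertices in $\{x_1=t\}$. If $a(t)>0$, let $h(t)$ be
the smallest power of two $h$ with $\sum_{|s-t|\le h}a(s)\le(\eps h)^d$. Then
$1\le\eps h(t)\le2n^{1/d}$. The sum of $(\eps h/n^{1/d})^{1/2}$ over the possible
values of $h$ is less than $5$. Hence there is $h$ such that, with $\rho=\eps h$,
a fraction at least $\frac15(\rho/n^{1/d})^{1/2}$ of these $t$ have $h(t)=h$.
Among them we can choose
\begin{equation}\label{many}
N\ge\tfrac{1}{25}K\eps_0\,(n^{1/d}/\rho)^{1/2}
\end{equation}
values with disjoint windows $[t-h,t+h]$. Each window contains at most $\rho^d$
vertices. By minimality of $h$, its middle half contains more than $(\rho/2)^d$.

In each of the two outer quarters of each window, choose $s$ with
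$a(s)\le2\rho^d/h$, and cut all edges between the hyperplanes $s$ and $s+1$. At
most $q=4\eps N\rho^{d-1}$ edges within $A$ are cut. The uncut edges split $A$
into connected sets $A_1,\dots,A_J$, with $J\le q+1$. After turning at most $q$
contacts into bonds, each $A_i$ carries an animal $\an_i$, and
$\omega(\an)\le e^{3\beta q}\prod_i\omega(\an_i)$. The animal $\an$ is determined
by the translation classes of the $\an_i$ and by one of at most $n^{C(q+1)}$
choices for their positions and for the modified edges.

Call $A_i$ \emph{inner} if it lies between the two cuts of a window, and let
$n_i=|A_i|$. Inner pieces have $n_i\le\rho^d$, and their total size $v$ is at
least $N(\rho/2)^d$. By \eqref{surface},
\[
\prod_{i\text{ inner}}Q_{n_i}\le e^{-c_0v/\rho},\qquad
Q_v\ge e^{-C_0v^\gamma}\ge e^{-2C_0N^{-1/d}v/\rho}.
\]
For $K$ large, \eqref{many} gives $N^{1/d}\ge4C_0/c_0$. Using \eqref{super}, we
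conclude that
\[
\prod_{i=1}^JQ_{n_i}\le Q_n\exp\big(-2^{-d-1}c_0N\rho^{d-1}\big).
\]
There are at most $n^{C(q+1)}$ choices for $J$, for the sizes, and for the set of
inner indices. Since $q\log n=4\eps_0N\rho^{d-1}$, for small $\eps_0$ the
probability of a given pair $(h,N)$ is at most $n^Ce^{-cN\rho^{d-1}}$. By
\eqref{many}, $N\rho^{d-1}\ge cn^{1/(2d)}$. Summing over $h$ and $N$ finishes the
proof.
\end{proof}

\subsection{Proof of Theorem \ref{firstorder}}
Now $p=1$, so an animal is a finite connected set $A$ of sites, and $r=1$. Put
\[
\ell=\lceil L/2\rceil,\qquad m=\ell^d,\qquad \kappa=m^{2/5}.
\]
Then $8m\le D\le Cm$. Constants depend only on $d$, and $m$ is large.

Partition $\bbZ^d$ into cubes of side $\ell$, called \emph{blocks}. We index them
by $\bbZ^d$ with the supremum distance. Blocks at distance $1$ are
\emph{adjacent}, and paths and connected sets of blocks refer to this relation.
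Distinct sites in equal or adjacent blocks are neighbours in $\bbG$, and
neighbouring sites lie in blocks at distance at most $2$. For a set $W$ of blocks,
$|W|$ is the number of its blocks, $\|W\|$ is the number of those adjacent to
$W^c$, and $A\cap W$ is the set of sites of $A$ in these blocks. A \emph{region}
is a finite set of blocks with connected complement. The letter $\Lambda$ now
denotes a cube of blocks.

The function $\varphi$ is convex and non-increasing, and large cubes show that
$\varphi\ge0$. Paths with lexicographically positive steps give
$\varphi(b)\ge\log(D/2)-bD$ for $b\ge0$. For an upper bound, take $b=6m^{-1}\log m$
and $z=\exp(-m^{-2/3})$, and count only edges inside blocks. A non-empty block then
has total weight
\[
\sum_{k=1}^m\binom mk z^ke^{-bk(m-k)}\le4m^{-2}+e^{-m^{1/3}}.
\]
An animal containing $0$ can meet $j$ blocks in at most $C^j$ ways. Hence
$\sum_nY_n(z)<\infty$, and $\varphi(b)\le m^{-2/3}$. By continuity, there is $b_0$
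with
\[
\varphi(b_0)=m^{-2/3},\qquad D^{-1}\log m\le b_0\le6m^{-1}\log m .
\]
Let $b_1=b_0+1/D$ and $D_1=D-5^d\sqrt m-2$. We will deduce the theorem from a gap
in the possible slopes of $\varphi$.

\begin{proposition}\label{gap}
For every $b\in[b_0,b_1]$, either $-\varphi'(b+)\le10D/\sqrt m$ or
$-\varphi'(b+)\ge D_1$. For $b=b_0$ the second alternative holds.
\end{proposition}

Indeed, convexity gives
$-\varphi'(b_1+)\le D(\varphi(b_0)-\varphi(b_1))\le Dm^{-2/3}$, so the first
alternative holds at $b_1$. The function $-\varphi'(b+)$ is non-increasing and
right-continuous. It therefore jumps across the gap at some $b_c\in(b_0,b_1]$.
Since $2f'(2b)=D-2+\varphi'(b)$, Theorem \ref{firstorder} follows with
$\beta_c=2b_c$.

It remains to prove Proposition \ref{gap}. We first define contours. Our estimates
for them hold for all \emph{admissible} parameters, meaning
\[
m|\log z|\le2m^{1/3},\qquad D^{-1}\log m\le b\le7m^{-1}\log m .
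\]

Let $A$ be a finite or cofinite set of sites, which we call particles. A block has
sign $-$ if it contains at most $\sqrt m$ particles, and sign $+$ if it contains at
most $\sqrt m$ vacancies. These particles or vacancies are its \emph{defects}. All
other blocks are \emph{bad}. A block is \emph{correct} if the blocks within
distance $2$ of it all have one and the same sign. A \emph{contour} is a component
$\Gamma$ of the set of incorrect blocks.

The \emph{pieces} of $\Gamma$ are $\Gamma$ itself and the components of $\Gamma^c$.
One component is infinite; the others are connected regions, called
\emph{interiors}. Let $V(\Gamma)$ be the union of $\Gamma$ and its interiors. By
Lemma \ref{boundaries}, $|V(\Gamma)|\le|\Gamma|^2$. By the same lemma, the blocks of
a component $O$ that are adjacent to $\Gamma$ form a connected set. They are
correct, so they have a common sign, which we call the sign of $O$. We note:
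\begin{equation}\label{buffer}
\parbox{0.8\textwidth}{Two blocks at distance at most $2$ in different pieces have
the same sign, which is the sign of any component containing one of them.}
\end{equation}
To see this, observe that if one of them lies in $O$, a shortest path between them
contains a block of $O$ adjacent to $\Gamma$.

A contour is \emph{external} if it lies in no interior of another contour. The sets
$V(\Gamma)$ of external contours are disjoint and not adjacent. Their outer
boundaries are connected, so every block outside them is joined to infinity by a
path of correct blocks.

For a component $O$ of $\Gamma^c$, let $A_O$ agree with $A$ on $O$, and be full or
empty elsewhere according to the sign of $O$. Let $A_\Gamma$ agree with $A$ on
$\Gamma$, and be full or empty on each component according to its sign. By
\eqref{buffer}, the contours of $A_O$ are the contours of $A$ lying in $O$. Also by
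\eqref{buffer}, $|\partial A_\Gamma|+\sum_O|\partial A_O|-|\partial A|$ is twice the
number of neighbouring pairs of defects in different pieces. There are at most
$Cm|\Gamma|$ such pairs, so
\begin{equation}\label{factor}
e^{-b|\partial A|}\le e^{\kappa|\Gamma|}\,e^{-b|\partial A_\Gamma|}
\prod_Oe^{-b|\partial A_O|}.
\end{equation}

\begin{lemma}\label{energy}
There is $c>0$ such that, with $\tau=c\sqrt m$, all admissible parameters satisfy
\[
\sum_{A\supset\Lambda^c}e^{-b|\partial A|}\le e^{2m^{1/5}|\Lambda|},\qquad
\sum_{A_\Gamma}z^{|A_\Gamma\cap\Gamma|}e^{-b|\partial A_\Gamma|}\le e^{-\tau|\Gamma|}.
\]
The second sum runs over all $A_\Gamma$ that can arise from a contour $\Gamma$.
\end{lemma}

\begin{proof}
Given $A$, let $k_x\le m/2$ be the number of minority sites (particles or
vacancies) in the block $x$. Call $x$ \emph{rough} if $k_x\ge5^{-d}m/10$, or if it is
adjacent to a block with the opposite majority. Call $x$ \emph{calm} if there is no
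rough block within distance $2$ of it.

Each rough block meets at least $cm^2$ edges of $\partial A$. So $|\partial A|$ is at
least $cm^2$ times the number of blocks that are not calm. Each minority site of a
calm block has at least $0.9D$ neighbours that are majority sites of the opposite
occupation. So also $|\partial A|\ge0.9D\sum_{x\text{ calm}}k_x$. A convex combination
of the two bounds gives
\[
b|\partial A|\ge\sum_{x\text{ calm}}0.8\,k_x\log m+\sum_{x\text{ not calm}}cm\log m .
\]
We now sum over each block separately. A block that is not calm contributes at most
$2^me^{-cm\log m}\le e^{-m}$. A calm block contributes at most
$2(1+m^{-0.8})^m\le2e^{m^{1/5}}$. This proves the first bound. A calm bad block
contributes at most $2\sum_{k>\sqrt m}(em^{-0.3})^k\le e^{-\sqrt m}$.

Within distance $2$ of each block of $\Gamma$ there is a bad block or a pair of
adjacent blocks of opposite signs. By \eqref{buffer}, these lie in $\Gamma$. Hence at
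least $5^{-d}|\Gamma|$ blocks of $\Gamma$ are bad or not calm in $A_\Gamma$. Moreover
$A_\Gamma$ is determined by its restriction to $\Gamma$. The second sum is therefore at
most $(2e^{\kappa})^{|\Gamma|}(2e^{-\sqrt m})^{5^{-d}|\Gamma|}$.
\end{proof}

We next define the two phases in a region $W$. Let $\Omega^-(W)$ consist of the sets
$A\subset W$ each of whose components meets a block within distance $2$ of $W^c$. Let
$\Omega^+(W)$ consist of the connected sets $A$ that contain all sites of $W^c$. For
the latter, let $\caK(A)$ be the set of blocks joined to infinity by a path of $+$
blocks. With $w(A)=z^{|A\cap W|}e^{-b|\partial A|}$ and $u\ge0$, put
\[
\Xi^-(W)=\sum_{A\in\Omega^-(W)}w(A),\qquad
\Xi^+_u(W)=\sum_{A\in\Omega^+(W)}w(A)\,e^{u|\caK(A)\cap W|}.
\]
The auxiliary field $u$ rewards only the dense phase that is attached to the boundary.
In particular it does not act inside an interior of sign $-$.

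Fix $b\in[b_0,b_1]$ and $z=e^{-\varphi(b)}\in[e^{-m^{-2/3}},1]$. By \eqref{rewrite},
$Y_n(z)\le1$ for all $n$. Hence
\begin{equation}\label{poly}
\text{the animals inside a set of $M$ sites have total weight at most $M^2$.}
\end{equation}
For a finite connected set $T$ of blocks, the \emph{skeleton} $\sk(T)$ is the set of
corner sites of its blocks. It is connected. Adding it to a finite set of particles
multiplies the weight by at least $e^{-\kappa|T|}$, since $bD\le C\log m$.

\begin{lemma}\label{dilute}
For every connected region $W$ we have $\Xi^-(W)\le e^{C\kappa\|W\|}$.
\end{lemma}

\begin{proof}
Let $T$ be the set of blocks of $W$ within distance $2$ of $W^c$. It is connected by
Lemma \ref{boundaries}, and $|T|\le C\|W\|$. The map $A\mapsto A\cup\sk(T)$ sends
$\Omega^-(W)$ to animals inside $W$, and is at most $2^{2^d|T|}$-to-one. Now use
\eqref{poly} and $|W|\le\|W\|^2$.
\end{proof}

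Let $u_*$ be the smallest $u\ge0$ such that
\begin{equation}\label{fill}
\Xi^+_u(W)\ge e^{-\kappa\|W\|}\qquad\text{for all regions }W .
\end{equation}
It exists because the condition is closed, and the full configuration shows that it
holds for $u=m^{1/3}$.

We record how \eqref{fill} is used. Suppose that $A\in\Omega^+(W)$ is full on disjoint
connected regions $T_i\subset W\cap\caK(A)$, and let $E=W\setminus\bigcup_iT_i$. Let
$T_i^\circ$ be the region formed by the blocks at distance at least $3$ from $T_i^c$.
Replace $A$ on each $T_i^\circ$ by an element of $\Omega^+(T_i^\circ)$. The layers
$T_i\setminus T_i^\circ$ remain full and are connected. So paths of particles, and paths
of $+$ blocks, can be rerouted through them. The result thus lies in $\Omega^+(W)$, and
its set $\caK$ contains $\caK(A)\cap E$ and the corresponding sets of the inserted
configurations. The edge boundary of a union of vacant sets is at most the sum of their
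boundaries. For fixed $T_i$ the replacement is injective, so summing over all such $A$
gives
\begin{equation}\label{refill}
\sum_Az^{|A\cap E|}e^{-b|\partial A|}e^{u_*|\caK(A)\cap E|}
\le\Xi^+_{u_*}(W)\prod_ie^{C\kappa\|T_i\|}.
\end{equation}

\begin{lemma}\label{dense}
At $u=u_*$ the following hold.
\begin{enumerate}
\item[(a)] In the ensemble $\Omega^+(\Lambda)$, each block has sign $+$ with probability
at least $1-e^{-\tau/4}$.
\item[(b)] $\psi:=\limsup_\Lambda|\Lambda|^{-1}\log\Xi^+_{u_*}(\Lambda)=0$.
\item[(c)] $\Xi^+_{u_*}(W)\le e^{C\kappa\|W\|}$ for every connected region $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $\Gamma$ is an external contour of $A\in\Omega^+(\Lambda)$, and let
$T_i$ be its interiors of sign $-$. They lie in $\Lambda$, they do not meet $\caK(A)$,
and $A_{T_i}\in\Omega^-(T_i)$. Let $A'$ be obtained by filling $\Gamma$ and all the $T_i$
with particles. Then $A'\in\Omega^+(\Lambda)$ and
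$\caK(A')\supset\caK(A)\cup\bigcup_iT_i$. With $E=\Lambda\setminus\bigcup_iT_i$, the bound
\eqref{factor} shows that the weight of $A$ is at most
\[
z^{|A'\cap E|}e^{-b|\partial A'|}e^{u_*|\caK(A')\cap E|}\cdot
e^{2\kappa|\Gamma|}z^{|A\cap\Gamma|}e^{-b|\partial A_\Gamma|}\prod_iw(A_{T_i}).
\]
Sum over $A'$ with \eqref{refill}, over the $A_{T_i}$ with Lemma \ref{dilute}, and then
over $A_\Gamma$ with Lemma \ref{energy}. Since $\sum_i\|T_i\|\le3^d|\Gamma|$ and
$\kappa=o(\tau)$, the probability that $\Gamma$ is an external contour is at most
$e^{-\tau|\Gamma|/2}$. A block whose sign is not $+$ lies in $V(\Gamma)$ for some external
$\Gamma$. There are at most $C^j$ candidates of size $j$, and (a) follows.

(b) By \eqref{fill}, $\psi\ge0$. Let $A$ be random in $\Omega^+(\Lambda)$. Let $g_x$ be the
number of edges of $\partial A$ whose vacant end is in the block $x$, and put
\[
t_x=|A\cap x|\log z-bg_x+u_*\mathbf 1_{x\in\caK(A)} .
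\]
The logarithm of the weight of $A$ is $\sum_{x\in\Lambda}t_x$. Let $W'\subset\Lambda$ be a
translate of a region $W$, and fill $W'^c$ with particles. This gives an element of
$\Omega^+(W')$ and can only increase $\caK$. The logarithm of its weight is at least
$\sum_{x\in W'}t_x-bI$, where $I$ counts the neighbouring pairs of vacancies of $A$ with
exactly one member in $W'$. By (a), $\bbE I\le C(m+e^{-\tau/4}m^2)\|W\|$. As in the proof
of \eqref{improved}, Lemma \ref{shearer} yields
\[
\log\Xi^+_{u_*}(W)\ge\psi|W|-C(\log m)\|W\| .
\]
Hence \eqref{fill} holds for $u=(u_*-\psi)\vee0$. If $u_*>0$, minimality gives $\psi=0$.

If $u_*=0$, let $\Lambda^+$ be $\Lambda$ with two layers of blocks added. The map
$A\mapsto A\cap\Lambda^+$ sends $\Omega^+(\Lambda)$ injectively to animals, and changes
weights by a factor $e^{o(|\Lambda|)}$. So $\psi=0$ by \eqref{poly}.

(c) We repeat the construction of Lemma \ref{upperNN} with blocks. Place $N$ copies of $W$
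in $\Lambda$, with period $\diam W+6\le C\|W\|$. Surround each copy by the blocks within
distance $2$ of it, which form a connected layer. Join these layers to each other and to
$\Lambda^c$ by paths of blocks, as before. Let $F$ be the union of the layers and paths, so
that $|F|\le CN\|W\|$. The rest $W'$ of $\Lambda$ is a region. Fill $F$ with particles and
choose configurations independently in $W'$ and in the copies. The result is connected, and
its set $\caK$ contains those of the parts. Therefore
\[
\Xi^+_{u_*}(\Lambda)\ge z^{m|F|}\,\Xi^+_{u_*}(W')\,\Xi^+_{u_*}(W)^N
\ge e^{-C\kappa(|F|+\|\Lambda\|)}\,\Xi^+_{u_*}(W)^N,
\]
and (c) follows from (b).
\end{proof}

The two alternatives in Proposition \ref{gap} correspond to $u_*=0$ and $u_*>0$. The next
two lemmas prove this, and so complete the proof of the theorem.

\begin{lemma}
If $u_*=0$, then $-\varphi'(b+)\le10D/\sqrt m$ and $b\ne b_0$.
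\end{lemma}

\begin{proof}
By Lemma \ref{dense}(a), the mean number of vacancies in $\Omega^+(\Lambda)$ is at most
$2\sqrt m|\Lambda|$. By Markov's inequality and \eqref{fill}, the configurations with at most
$4\sqrt m|\Lambda|$ vacancies have total weight at least $e^{-o(|\Lambda|)}$.

For large $\Lambda$, the corresponding animals $A\cap\Lambda^+$ have size
$n\in[m|\Lambda|/2,2m|\Lambda|]$ and at most $5D\sqrt m|\Lambda|\le10Dn/\sqrt m$ boundary edges.
So along a sequence of $n$, animals with at most $10Dn/\sqrt m$ boundary edges contribute
$e^{-o(n)}$ to $Y_n(z)$. This gives $\varphi(b+\delta)\ge\varphi(b)-10\delta D/\sqrt m$ for all
$\delta>0$.

If $b=b_0$, then $z^m=e^{-m^{1/3}}$. By Lemma \ref{energy}, the same configurations have total
weight at most $\exp\big((2m^{1/5}-m^{1/3}/2)|\Lambda|\big)$, which is a contradiction.
\end{proof}

\begin{lemma}
If $u_*>0$, then $-\varphi'(b+)\ge D_1$.
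\end{lemma}

\begin{proof}
Let $\delta>0$ be small, depending on $m$ and $u_*$. Let $w_\delta$ be the weight $w$ at the
admissible parameters $(ze^{\delta D_1},b+\delta)$. Put $R=\lceil\log(1/\delta)\rceil$, and call a
contour \emph{large} if $|\Gamma|>R$ and \emph{small} otherwise.

Let $\widehat\Omega^\pm(W)$ consist of those $A\in\Omega^\pm(W)$ for which all blocks in $W^c$ or
adjacent to $W^c$ are correct. Suppose that $A$ lies in one of these sets or is an animal, and that
$O$ is an interior of one of its contours. Every particle in $O$ is joined to a particle outside
$O$. Hence $A_O\in\widehat\Omega^\pm(O)$, with the sign of $O$. We prove by induction on $|W|$ that,
for connected regions $W$,
\begin{equation}\label{induction}
\sum_{A\in\widehat\Omega^+(W)}w_\delta(A)\le\Xi^+_{u_*}(W),\qquad
\sum_{A\in\widehat\Omega^-(W)}w_\delta(A)\le\Xi^-(W).
\end{equation}
Interiors of contours in $\widehat\Omega^\pm(W)$ are smaller than $W$, so we may assume
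\eqref{induction} for them.

To \emph{erase} an external contour $\Gamma$ means to make $V(\Gamma)$ full or empty, according to
the sign outside. By \eqref{factor}, the weight of $A$ is at most the weight of the erased
configuration, with no fugacity counted in $V(\Gamma)$, multiplied by
\[
e^{\kappa|\Gamma|}z^{|A\cap\Gamma|}e^{-b|\partial A_\Gamma|}\prod_{O\text{ interior}}w(A_O).
\]
By Lemmas \ref{energy}, \ref{dilute} and \ref{dense}(c), the sum of this factor over all contents of
$V(\Gamma)$ is at most $e^{-\tau|\Gamma|/2}$. By the induction hypothesis, the same is true for
$w_\delta$. Several external contours can be erased one after the other. Finally, let $\sum^*$ denote
a sum over contours with a given lexicographically first block. For $m$ large and $\delta$ small,
\begin{equation}\label{sums}
\sideset{}{^*}\sum_{\Gamma\text{ large}}e^{-\tau|\Gamma|/4}\le\frac\delta2,\qquad
\sideset{}{^*}\sum_{\Gamma\text{ small}}\big(e^{\delta Dm|\Gamma|^2}-1\big)e^{-\tau|\Gamma|/4}
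\le\frac\delta2 .
\end{equation}
For the second bound we used $\delta DmR^2\le1$.

\emph{The dense phase.} Let $A\in\widehat\Omega^+(W)$. Erase its large external contours $\Gamma_i$,
call the result $A'$, and put $E=W\setminus\bigcup_iV(\Gamma_i)$. Each small external contour encloses
at most $R^2$ blocks, and is adjacent to a block of $W$ outside all the sets $V(\Gamma)$. Such blocks
belong to $\caK(A')$. Hence $|\caK(A')\cap E|\ge|E|/(1+3^dR^2)$. For small $\delta$ we have
$u_*/(1+3^dR^2)\ge\delta Dm+\delta$, and so
\[
(ze^{\delta D_1})^{|A'\cap E|}e^{-(b+\delta)|\partial A'|}
\le e^{-\delta|E|}\,z^{|A'\cap E|}e^{-b|\partial A'|}e^{u_*|\caK(A')\cap E|}.
\]
Sum over the erased contents, and over $A'$ by means of \eqref{refill} with $T_i=V(\Gamma_i)$. We obtain
\[
\sum_{A\in\widehat\Omega^+(W)}w_\delta(A)\le\Xi^+_{u_*}(W)
\sum_{\{\Gamma_i\}}e^{-\delta|E|}\prod_ie^{-\tau|\Gamma_i|/4}.
\]
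The last sum runs over families of large contours with disjoint sets $V(\Gamma_i)\subset W$. It is at
most $1$ for any finite set $W$, by induction on its size. Indeed, the first block of $W$ either lies
in $E$ or is the first block of some $\Gamma_i$, and $e^{-\delta}+\delta/2\le1$. This proves the first
half of \eqref{induction}.

\emph{The dilute phase.} Let $A\in\widehat\Omega^-(W)$. Erase its large external contours and call the
result $A'$. A particle in a correct $-$ block has at least $D_1+2$ vacant neighbours. Therefore
\[
w_\delta(A')\le w(A')\,e^{-2\delta|A'|}\prod_{\Gamma}
\Big(1+\big(e^{\delta Dm|\Gamma|^2}-1\big)\Big),
\]
where the product is over the small external contours. Expand the product, and erase also the contours
selected in the expansion, now at the parameters $(z,b)$. Then add the skeleton $\sk(\Gamma)$ of every
erased contour, and call the result $A''$.

We check that $A''\in\Omega^-(W)$. Let a site outside $V(\Gamma)$ have a neighbour in $V(\Gamma)$. Then it
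also has a neighbour in $\sk(\Gamma)$. If the first neighbour lies in a block of $\Gamma$, take the nearest
corner of that block. Otherwise the block of the site is adjacent to $\Gamma$, and the claim is clear. So
all connections through $V(\Gamma)$, including those between two erased contours, are preserved. In
addition, a block of $V(\Gamma)$ within distance $2$ of $W^c$ belongs to $\Gamma$. So every component
still meets such a block.

Given $A''$ and the erased contours, the configuration outside them is determined. The first block of each
erased contour contains a particle of $A''$. Adding a skeleton costs at most a factor
$e^{2\kappa|\Gamma|}$, including the change in $e^{-2\delta|\cdot|}$. Summing over the erased contents and
using \eqref{sums}, we find
\begin{equation}\label{final}
\sum_Aw_\delta(A)\le\sum_{A''}w(A'')\,e^{-2\delta|A''|}(1+\delta)^{|A''|}\le\sum_{A''}w(A'').
\end{equation}
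This proves the second half of \eqref{induction}.

Now apply the last argument to the animals $A$ that have $n$ sites and contain $0$. Each $A''$ is again an
animal. It has at most $Cn$ sites, since every incorrect block is within distance $2$ of a particle, and it
lies within distance $CLn$ of the origin. By \eqref{poly}, the right side of \eqref{final} is bounded by a
polynomial in $n$. Hence $\varphi(b+\delta)\le\varphi(b)-\delta D_1$ for all small $\delta$, as required.
\end{proof}

\section{Appendix}

We collect the standard facts used above. For the connectivity statements in the first lemma see
\cite{Ti} and \cite[Appendix B]{FV}. The counting bounds follow from them and from the exponential bound on
the number of connected sets. The volume bounds follow from the Loomis--Whitney inequality.

\begin{lemma}\label{boundaries}
(a) On the nearest neighbour lattice, let $U$ be finite with $U$ and $U^c$ connected. Then the set of sites at
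supremum distance $1$ from $U$ is connected. Moreover $|\partial U|\ge2d|U|^\gamma$ and
$|\partial U|\ge\diam U+1$. At most $C^j$ such sets contain a given site and have $|\partial U|=j$.

(b) Let $W$ be a connected region of blocks. Then the blocks of $W$ adjacent to $W^c$ form a connected set, and
so do the blocks of $W^c$ adjacent to $W$. Moreover $\diam W\le\|W\|$ and $|W|\le\|W\|^2$. At most $C^j$
connected sets $\Gamma$ of $j$ blocks have a given block in $V(\Gamma)$.
\end{lemma}

\begin{lemma}\label{shearer}
For each cube $\Lambda$, let $(\sigma_x,t_x)_{x\in\Lambda}$ be random variables. Assume that the $\sigma_x$ take
values in a fixed finite set and that the $t_x$ are uniformly bounded. For $S\subset\Lambda$ put
$\Phi(S)=\Ent((\sigma_x)_{x\in S})+\bbE\sum_{x\in S}t_x$. Then for every finite $W$, as $|\Lambda|\to\infty$,
\[
\max_{y:\,W+y\subset\Lambda}\Phi(W+y)\ge\frac{|W|}{|\Lambda|}\,\Phi(\Lambda)-o(1).
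\]
\end{lemma}

\begin{proof}
There are $(1-o(1))|\Lambda|$ translates. They cover all but $o(|\Lambda|)$ points of $\Lambda$ exactly $|W|$
times. Shearer's inequality \cite{CGFS} states that if a family of sets covers each index at least $k$ times,
then the sum of their entropies is at least $k$ times the joint entropy. Applying it to the points covered $|W|$
times gives $\sum_y\Phi(W+y)\ge|W|\Phi(\Lambda)-o(|\Lambda|)$.
\end{proof}

\begin{lemma}\label{allsizes}
Let $g(n)$ be $C\log n$ or $Cn^\gamma$, and let $c\in(0,1)$. Suppose that for every large $n$ there is
$k\in[cn,n]$ with $Q_k\ge e^{-g(n)}$. Then, for some $C'$ and all $n\ge2$, we have $Q_n\ge e^{-C'(\log n)^2}$ in
the first case and $Q_n\ge e^{-C'n^\gamma}$ in the second.
\end{lemma}

\begin{proof}
By \eqref{super}, $Q_n\ge e^{-g(n)}Q_{n-k}$ with $n-k\le(1-c)n$, where $Q_0=1$. Iterate until the remaining size
is bounded.
\end{proof}

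\end{document}
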